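# The critical regularity in the KAM theorem is (3d+1)/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a nondegenerate integrable Hamiltonian with $d\ge2$ degrees of freedom. We prove that invariant tori fill almost all of phase space after any perturbation that is small in $C^r$, or only in the $L^2$-Sobolev space of order $r$, provided $r>(3d+1)/2$. The best previous condition was $r>2d$, and it had been conjectured to be necessary. The new exponent is sharp in both scales. For area-preserving twist maps, Moser's theorem holds in $C^{5/2+\varepsilon}$.

## 1. Introduction

Let $d\ge 2$, let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, and let $B\subset\mathbb R^d$ be bounded, open and convex. Consider
$$H(x,y)=h(y)+P(x,y),\qquad (x,y)\in\mathbb T^d\times B,$$
where $h$ is *nondegenerate*: $\nabla h$ is a $C^1$ diffeomorphism of $B$ onto its image. The KAM theorem says that invariant tori fill most of phase space when $P$ is small in a strong enough norm. We determine how many derivatives this norm must control.

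A *Lagrangian graph* is the graph of a Lipschitz map $\psi=c+\nabla S$ on the torus. It is a *KAM torus* if $\psi$ is $C^1$, $H$ is constant on it, and
$$\partial_yH(u,\psi\circ u)=Du\,\omega$$
for a $C^1$ diffeomorphism $u$ of $\mathbb T^d$ and a Diophantine vector $\omega$. The curves $t\mapsto(u,\psi\circ u)(\theta+t\omega)$ then solve Hamilton's equations.

We write $W^r$ for the $L^2$-Sobolev space of order $r$. On our domains $C^{r'}\subset W^r$ for $r'>r$.

### Previous results

* **Tori of nearly full measure.** Pöschel [14] obtained these for perturbations small in $C^r$ with $r>3d-1$. Bounemoura [2] and Koudjinan [9] lowered this to $r>2d$.
* **A single torus.** The condition $r>2d$ is classical; see Salamon [16]. Albrecht [1] and Paulusch [13] reach $C^{2d}$ with a Dini condition. For twist maps of the annulus, Moser's theorem [12] was brought down to $C^3$ by Herman [6].
* **Destruction of a prescribed torus.** This is possible in $C^{2d-\varepsilon}$ (Cheng and Wang [3]), and in $C^{3-\varepsilon}$ for twist maps [6].
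* **Destruction of all tori.** Herman achieved this in $C^{d+1-\varepsilon}$, and in $C^{2-\varepsilon}$ for twist maps [6, 8]. See also Wang [17], who asks for the optimal exponent.

Conjecture 2 in [9] states that small $C^r$ perturbations of a nondegenerate integrable $C^r$ Hamiltonian have a positive measure set of KAM tori if and only if $r>2d$. For $r<2d$, to my knowledge, it was not known that even one torus must survive.

### New results

Put
$$r_d=\frac{3d+1}{2}<2d .$$

**Theorem 1.** *Let $r>r_d$, let $h\in W^r(B)$ be nondegenerate, and let $\mu>0$. There is $\varepsilon>0$ such that, if $\|P\|_{W^r(\mathbb T^d\times B)}\le\varepsilon$, then $h+P$ has a family of KAM tori covering each fibre $\{x\}\times B$ up to a set of measure at most $\mu$. For each of these tori, $\psi$ is $\mu$-close to a constant in $C^d$ and $u$ is $\mu$-close to the identity in $C^1$.*

*In particular, the same holds with $C^r$ in place of $W^r$.*

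This disproves the "only if" part of the conjecture in every dimension. It does not conflict with [3], because the set of surviving frequencies depends on $P$.

**Theorem 2.** *Let $n\ge1$, let $h$ be smooth and nondegenerate on $B\subset\mathbb R^n$, and put $F_0(x,y)=(x+\nabla h(y),y)$. Let $s>\frac{3n}2+1$ and $\mu>0$. Every exact symplectic map sufficiently $C^s$-close to $F_0$ has invariant Lagrangian graphs covering $\mathbb T^n\times B$ up to measure $\mu$. On each of them it is $C^1$-conjugate to a Diophantine translation.*

For twist maps of the annulus the condition is $s>5/2$.

To state the converse, define on $\mathbb T^n\times\mathbb R^n$
$$F_V(x,y)=(x+y+\nabla V(x),\;y+\nabla V(x)).$$

**Theorem 3.** *Let $n=d-1$, $r<r_d$ and $\varepsilon>0$.*

*(a) There is $V\in C^\infty(\mathbb T^n)$ with $\|V\|_{C^r}<\varepsilon$ such that the union of all invariant Lagrangian graphs of $F_V$ has measure less than $\varepsilon$ in $\mathbb T^n\times[0,1]^n$.*

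*(b) There is $V\in C^\infty(\mathbb T^n)$ with $\|V\|_{W^r}<\varepsilon$ such that $F_V$ has no invariant Lagrangian graph.*

*Both statements also hold for flows on $\mathbb T^d\times B$, with smooth perturbations of the nondegenerate convex Hamiltonian $h(y,E)=\exp(E+|y|^2/2)$, where $(y,E)\in B\subset\mathbb R^n\times\mathbb R$.*

Thus the exponents in Theorems 1 and 2 are sharp. In the Sobolev scale, $r_d$ separates survival of almost all tori from possible destruction of all of them. Part (b) is Herman's construction [6, 8], measured in a different norm. Part (a) is new.

We do not treat the endpoint $r=r_d$. Nor do we decide whether some exceptional torus must survive $C^r$-small perturbations when $d+1\le r\le r_d$.

### Method

We use a momentum shift resembling the one in Marò's theorem on the relativistic pendulum [11]. There the force $g(q)+f(t)$ is not small. It is absorbed by the momentum shift $p=P+G(q)+F(t)$, where $G+F$ is the primitive of the force along the limiting motion $\dot q=1$. What has to be controlled is this primitive, rather than the force itself.

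Here a shift is made at every scale. The part of $P$ with frequency about $N$ has size $N^{-r}$. It can be absorbed by a momentum shift, as in Kolmogorov's iteration, if the primitive of its force along the current torus is much smaller than $N^{-d}$. The worst-case bound for this primitive is $N^{d-r}$, which gives $r>2d$. We show that its root mean square over the tori is essentially $N^{(d+1)/2-r}$, which gives $r>r_d$.

For flat tori this gain is a form of velocity averaging [5]. Lai [10] recently used a related gain, in the time variable, for Duffing equations. The difficulty here is that the tori have been deformed by all earlier scales, and their conjugacies depend very roughly on the frequency. Their graphs, however, are Lipschitz in the frequency, as Bounemoura [2] observed for $r>2d$. Lemma 4 is an averaging lemma that needs only this kind of information.

**Notation.** For functions on $\mathbb T^d$, $\langle g\rangle$ is the mean, $|g|_\infty$ is the supremum on the real torus, and $\|g\|_2$ is the $L^2$ norm. The *strip of width $s$* is $\{|\operatorname{Im}\theta|\le s\}$.

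## 2. An averaging lemma for deformed tori

For $g\in L^2(\mathbb T^d)$, $\omega\in\mathbb R^d$ and $\rho>0$, put
$$\mathcal E_\rho(g,\omega)^2=\sum_{k\ne0}|\hat g_k|^2\,\varpi_\rho\Big(\frac{k\cdot\omega}{|k|}\Big),\qquad \varpi_\rho(t)=\frac{\rho^2}{\rho^2+t^2}.$$
This measures the nearly resonant part of $g$. The quantity $\mathcal E_\rho$ is a seminorm in $g$, is at most $\|g\|_2$, and increases with $\rho$. Minimizing separately over each Fourier coefficient gives
$$\mathcal E_\rho(g,\omega)^2=\min_{c\in\mathbb R,\ \chi\in W^1}\Big(\|g-c-\omega\cdot\nabla\chi\|_2^2+\rho^2\|\nabla\chi\|_2^2\Big).\tag{1}$$

**Lemma 4.** *For every $\eta\in(0,1)$ there are $\kappa,C>0$, depending only on $d$ and $\eta$, with the following property. Let $\Omega$ be a Borel subset of a cube of side $1/N$, and let $m,\sigma>0$. For $\omega\in\Omega$, let $\phi_\omega\in L^2(\mathbb T^d)$ and let $u_\omega$ be a $C^1$ diffeomorphism of $\mathbb T^d$, both measurable in $\omega$. Put $X_\omega=(Du_\omega\,\omega)\circ u_\omega^{-1}$. Assume that, for all $\omega,\omega'\in\Omega$,*
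$$|Du_\omega-\mathrm{Id}|_\infty\le\kappa,\qquad |X_\omega-X_{\omega'}-(\omega-\omega')|_\infty\le\kappa(|\omega-\omega'|+\sigma),$$
$$\|\phi_\omega\|_2\le m,\qquad \|\phi_\omega-\phi_{\omega'}\|_2\le mN(|\omega-\omega'|+\sigma).$$
*Then for every $\rho\ge\sigma$,*
$$\int_\Omega\mathcal E_\rho(\phi_\omega\circ u_\omega,\omega)^2\,d\omega\le C\,N^{-d}m^2\,(N\rho)^{1-\eta}.$$

*Proof.* Write $g_\omega=\phi_\omega\circ u_\omega$. Let $\lambda\le1/10$ be the reciprocal of an integer, and take $\kappa=\lambda$. Until $\lambda$ is chosen, constants depend only on $d$.

*Step 1: freezing the function.* Let $\omega,\omega'\in\Omega$ lie in a cube of side $\rho\ge\sigma$, and put $\Theta=u_{\omega'}^{-1}\circ u_\omega$. Then
$$D\Theta\,\omega=\omega'+Du_{\omega'}(\Theta)^{-1}(X_\omega-X_{\omega'})\circ u_\omega=\omega+O(\lambda\rho).$$
If $g_{\omega'}=c+\omega\cdot\nabla\chi+\alpha$, then
$$g_{\omega'}\circ\Theta=c+\omega\cdot\nabla(\chi\circ\Theta)+\alpha\circ\Theta+(\omega-D\Theta\,\omega)\cdot(\nabla\chi)\circ\Theta .$$
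The derivatives of $\Theta^{\pm1}$ are bounded, and $g_\omega-g_{\omega'}\circ\Theta=(\phi_\omega-\phi_{\omega'})\circ u_\omega$. Hence (1) gives
$$\mathcal E_{\lambda\rho}(g_\omega,\omega)\le C\,\mathcal E_{\lambda\rho}(g_{\omega'},\omega)+CmN\rho.\tag{2}$$

*Step 2: averaging the frozen function.* Divide the cube into $\lambda^{-d}$ subcubes $J'$ of side $\lambda\rho$, and take any points $\omega_{J'}\in J'$. For every unit vector $\mathbf n$,
$$\lambda^d\sum_{J'}\varpi_{\lambda\rho}(\mathbf n\cdot\omega_{J'})\le C\lambda\,\varpi_\rho(\mathbf n\cdot\omega').\tag{3}$$
Indeed, if $|\mathbf n\cdot\omega'|\ge2\sqrt d\,\rho$, each summand is at most $C\lambda^2\varpi_\rho(\mathbf n\cdot\omega')$. Otherwise $\varpi_\rho(\mathbf n\cdot\omega')\ge1/C$. Each slab $\{l\lambda\rho\le\mathbf n\cdot\omega<(l+1)\lambda\rho\}$ meets at most $C\lambda^{1-d}$ subcubes, so the left side is at most $C\lambda\sum_{l\in\mathbb Z}(1+l^2)^{-1}$. This proves (3).

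*Step 3: iteration.* Divide the original cube into cubes $J$ of side $\rho_i=\lambda^i/N$, and put
$$Y_i=\lambda^{id}\sum_{J\cap\Omega\neq\emptyset}\ \sup_{\omega\in J\cap\Omega}\mathcal E_{\rho_i}(g_\omega,\omega)^2 .$$
Then $Y_0\le Cm^2$. In each $J$ fix one $\omega'\in\Omega$, apply (2), and apply (3) to each Fourier mode of $g_{\omega'}$. Whenever $\rho_i\ge\sigma$, this gives
$$Y_{i+1}\le C_0\lambda Y_i+C_0m^2\lambda^{2i},\qquad C_0=C_0(d).$$
Choose $\lambda$ so that $2C_0\lambda\le\lambda^{1-\eta}$. By induction, $Y_i\le C(d,\eta)\,m^2\lambda^{(1-\eta)i}$ as long as $\rho_i\ge\sigma$.

If $\rho_{i+1}<\rho\le\rho_i$, the integral in the lemma is at most $N^{-d}Y_i$, which gives the claim. If $\rho>1/N$, use $\mathcal E_\rho\le Cm$. ∎

## 3. Proof of Theorem 1

### 3.1. Parameters and smoothing

We may assume $r=r_d+5\delta$ with $0<\delta<1/10$. Put
$$\eta=\frac{\delta}{100d},\qquad\nu=d+\eta,\qquad N_{j+1}=N_j^{1+\eta},\qquad\sigma_j=N_j^{-d-\delta},$$
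where $N_0$ is large. Constants $C$ do not depend on $N_0$, $j$ or the frequency. The symbol $o(\cdot)$ refers to $N_0\to\infty$, uniformly in $j$ and the frequencies.

At stage $j$ we write $N=N_j$ and $M=N_{j+1}$. We often use
$$M^\nu\le N^{d+\delta/10},\qquad M^p\le N^{p+\delta/10}\quad(0\le p\le10d).$$

Fix a compact convex set $B'\subset B$ with $|B\setminus B'|<\mu/2$. Multiply $h$ and $P$ by a smooth cutoff in $y$, supported in $B$ and equal to $1$ near $B'$. Choose $\varepsilon$ so small that, after this, $\|P\|_{W^r}\le N_0^{-r}$.

Let $\pi_N$ be the Fourier projection on $\mathbb T^d\times\mathbb R^d$ to frequencies of length at most $N$. Following Moser's smoothing method, put
$$H_0=h_0=\pi_{N_0}h,\qquad H_{j+1}=\pi_{N_j}(h+P),\qquad R_j=H_{j+1}-H_j .$$
Each $R_j$ is entire, has frequencies at most $N_j$, and satisfies
$$\|R_j\|_{L^2}\le N_j^{-r_d-4\delta}.\tag{4}$$
For $j\ge1$ this follows from $\|R_j\|_{L^2}\le CN_{j-1}^{-r}$. Since $r>d+1$, we have $H_j\to H$ in $C^1$.

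Since $r-d/2>5/2$, the function $(1+|\xi|)^{5/2}\hat h(\xi)$ is integrable. Thus $h_0\to h$ in $C^2$ as $N_0\to\infty$, and $h_0$ is uniformly bounded in $C^{2,1/2}$ on $\{|\operatorname{Im}y|\le20/N_0\}$. In particular, $\nabla h_0$ is uniformly bi-Lipschitz on $B'$. For $\omega\in\nabla h_0(B')$, define $a\in B'$ and $A_0$ by
$$\nabla h_0(a)=\omega,\qquad A_0=D^2h_0(a).$$
Then $|A_0^{\pm1}|\le C$.

Let $\Omega_0$ be the set of $\omega\in\nabla h_0(B')$ such that
$$|k\cdot\omega|\ge N_j^{1-\nu}\qquad\text{for all }j\ge0\text{ and }0<|k|\le4N_j .$$
These vectors are Diophantine. The excluded set has measure at most $C\sum_jN_j^{-\eta}=o(1)$.

For a trigonometric polynomial $g$ of degree at most $2M$, let $\mathcal Lg$ be the mean-zero solution of $\omega\cdot\nabla\mathcal Lg=g-\langle g\rangle$. The numbers $k\cdot\omega$ with $|k|\le2M$ are $M^{1-\nu}$-separated. As in Rüssmann [15], Cauchy–Schwarz therefore gives
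$$|\mathcal Lg|_\infty\le CM^{\nu-1}\|g\|_2.\tag{5}$$

We use two more standard facts.

* By Bernstein's inequalities, such a polynomial satisfies $|g|+M^{-1}|\nabla g|\le C|g|_\infty$ on the strip of width $4/M$.
* Let $\Pi$ denote truncation at degree $M$. If $g$ is holomorphic and bounded by $C$ on the strip of width $1/(4N)$, then $|g-\Pi g|_\infty=O(N^{-10d})$. We call errors of this size *negligible*.

### 3.2. The inductive statement

We construct Borel sets $\Omega_0\supset\Omega_1\supset\cdots$. For $\omega\in\Omega_j$ we construct real-analytic maps $u=u^j_\omega$ and $v=v^j_\omega$, continuous in $\omega$, such that $u-\mathrm{id}$ and $v$ are periodic and $v\cdot du$ is closed. Put $\psi^j=v\circ u^{-1}$, and let $\Gamma^j$ be its real graph. The invariance errors are
$$e=H_j(u,v)-\langle H_j(u,v)\rangle,\qquad f=Du^{-1}\partial_yH_j(u,v)-\omega ,$$
where $Du^{-1}$ is the inverse matrix. We require the following.

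**(A)** On the strip of width $1/N_j$,
$$|u-\mathrm{id}|+|Du-\mathrm{Id}|+|v-a|+|Dv|\le\sum_{i<j}N_i^{-\delta}.$$

**(B)** $\|e\|_2\le N_j^{-2d-3\delta}$ and $|f|_\infty\le N_j^{-d-3\delta}$.

**(C)** For $i<j$, $|\psi^{i+1}-\psi^i|\le N_i^{-d-3\delta/2}$ on the strip of width $1/(2N_{i+1})$.

**(D)** For $i<j$, $|R_i|\le N_i^{-d-1/2-2\delta}$ on the complex $20/N_i$-neighbourhood of $\Gamma^i$.

For $j=0$ take $u=\mathrm{id}$ and $v=a$. Assume now that the construction is complete up to stage $j$.

The right side of (A) is $o(1)$. Hence $u^{-1}$ and $\psi^j$ are holomorphic on the strip of width $1/(2N_j)$.

By (C), $\Gamma^j$ lies within $1/N_i$ of $\Gamma^i$ for $i<j$. By (D) and Cauchy's estimates,
$$|DR_i|\le CN_i^{-3/2},\qquad|D^2R_i|\le CN_i^{-1/2}\tag{6}$$
on the complex $10/N_i$-neighbourhood of $\Gamma^j$.

Introduce the symplectic chart
$$\Phi(\theta,\xi)=\big(u(\theta),\ v(\theta)+Du(\theta)^{-T}\xi\big).$$
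Summing (6) over $i$, we see that $K=H_j\circ\Phi$ satisfies
$$|K|+|\partial_\xi K|\le C,\qquad\partial_\xi^2K=A_0+o(1)\qquad\text{for }|\operatorname{Im}\theta|,|\xi|\le1/N_j.\tag{7}$$
Once (D) is known for $i=j$, the same bounds hold for $H_{j+1}\circ\Phi$.

### 3.3. Dependence on the frequency

Primes denote objects attached to a second frequency $\omega'$. Put $X^j=(Du\,\omega)\circ u^{-1}$.

**Lemma 5.** *Let $\omega,\omega'\in\Omega_j$ and $\ell=|\omega'-\omega|$. Then*
$$|\psi'^j-\psi^j-(a'-a)|_\infty=o(\ell+\sigma_j),\tag{8}$$
$$|X'^j-X^j-(\omega'-\omega)|_\infty=o(\ell+\sigma_j).\tag{9}$$

*Proof.* For $i\le j$, let $D_i$ be the left side of (8) at stage $i$. Then $D_0=0$, and (C) gives
$$D_{i'}\le D_i+CN_i^{-d-3\delta/2}=D_i+o(\sigma_{i+1})\qquad(i\le i'\le j).\tag{10}$$

We claim that
$$\ell\le\sigma_i\quad\Longrightarrow\quad D_i=o(\ell+\sigma_{i+1}).\tag{11}$$
We argue by induction on $i$. Statement (11) for $i-1$ and (10) give $D_i\le\sigma_i$. This is all we use from the previous step, so the constants do not accumulate.

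Work at stage $i$, with $N=N_i$ and $M=N_{i+1}$. In the chart $\Phi$ of the first torus, the second torus is the graph of
$$\xi=Du^T(\psi'\circ u-v)=c+\nabla S .$$
This function is holomorphic and bounded on the strip of width $1/(4N)$, and $|\xi|_\infty\le C\sigma_i$. By (7),
$$K(\theta,\xi(\theta))=\text{const}+e+(\omega+f)\cdot\xi+O(\sigma_i^2).$$
The left side equals a constant plus $e'\circ u'^{-1}\circ u$. Since $\omega\cdot\nabla S$ has mean zero, (B) gives $\|\omega\cdot\nabla S\|_2\le C\sigma_i^2$. Truncating and using (5), we obtain
$$|\nabla S|_\infty\le CM^\nu\sigma_i^2+O(N^{-10d})=o(\sigma_{i+1}).$$

To determine $c$, put $\Theta=u^{-1}\circ u'$. By the definition of $f'$ and by (7),
$$D\Theta\,(\omega'+f')=\partial_\xi K(\Theta,\xi\circ\Theta)=\omega+f\circ\Theta+(A_0+o(1))\,\xi\circ\Theta .$$
Take means and use $\langle D\Theta\rangle=\mathrm{Id}$. This gives
$$\omega'-\omega=A_0c+o(|c|)+o(\sigma_{i+1}).$$
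Also $\omega'-\omega=A_0(a'-a)+o(\ell)$. Hence $c=a'-a+o(\ell+\sigma_{i+1})$. Since $(\psi'-\psi)\circ u=Du^{-T}\xi$, (11) follows.

If $\ell>\sigma_0$, then (8) follows from (10) with $i=0$. Otherwise take the largest $i\le j$ with $\ell\le\sigma_i$. Either $i=j$ or $\sigma_{i+1}<\ell$. In both cases (10) and (11) give (8).

For (9), condition (B) gives
$$X^j(x)=\nabla h_0(\psi^j(x))+\sum_{i<j}\partial_yR_i(x,\psi^j(x))+o(\sigma_j).$$
By (8), (A) and the uniform continuity of $D^2h_0$,
$$\nabla h_0(\psi'^j)-\nabla h_0(\psi^j)=\omega'-\omega+o(\ell+\sigma_j).$$
Finally,
$$|\partial_yR_i(x,\psi'^j)-\partial_yR_i(x,\psi^j)|\le CN_i^{-1/2}|\psi'^j-\psi^j|.$$
To see this, use the second bound in (6) if $|\psi'^j(x)-\psi^j(x)|\le1/N_i$, and the first bound at both points otherwise. Summing over $i$ proves (9). ∎

### 3.4. Choice of the frequencies

Write $R=R_j$, and let $g=R(u,v)$ be its restriction to the current torus.

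**Lemma 6.** *There is a Borel set $\Omega_{j+1}\subset\Omega_j$ with $|\Omega_j\setminus\Omega_{j+1}|\le CN^{-2\delta}$ such that, for $\omega\in\Omega_{j+1}$, the bound in (D) holds for $i=j$, and*
$$\|\partial_yR(u,v)\|_2\le CN^{-d-1/2-3\delta},\qquad|\nabla\mathcal L\Pi g|_\infty\le N^{-d-2\delta}.\tag{12}$$

*Proof.* Partition frequency space into cubes $J$ of side $1/N$. In each cube meeting $\Omega_j$, choose one frequency of $\Omega_j$ and call its graph function $\psi_J$. Estimate (8) has two consequences:

* $|\psi^j_\omega-\psi_J|_\infty\le C_1/N$ for $\omega\in J\cap\Omega_j$;
* for every $x$, the balls of radius $1/N$ centred at the points $\psi_J(x)$ have bounded overlap.

Define
$$R_J^*(x)=\sup\big\{|R((x,\psi_J(x))+z)|:\ z\in\mathbb C^{2d},\ |z|\le(C_1+30)/N\big\},\qquad m_J=\|R_J^*\|_2.$$
Let $|y-\psi_J(x)|\le1/N$. By the mean value inequality, $R_J^*(x)^2$ is at most $C$ times the average of $|R((x,y)+z)|^2$ over $|z|\le(C_1+32)/N$. For these $z$, Plancherel's theorem gives $\|R(\cdot+z)\|_{L^2}\le C\|R\|_{L^2}$. Integrating in $y$ and $x$, and summing over $J$, we get from (4)
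$$\sum_JN^{-d}m_J^2\le C\|R\|_{L^2}^2\le CN^{-2r_d-8\delta}.\tag{13}$$

*First exclusion.* Discard the cubes with $m_J>N^{-r_d-3\delta}$. By (13), their total measure is at most $CN^{-2\delta}$.

Let $\omega$ lie in a remaining cube. At any point of the complex $20/N$-neighbourhood of $\Gamma^j$, the value of $|R|$ is at most $R^*_J(x)$ for all $x$ in some ball of radius $1/N$. It is therefore at most
$$CN^{d/2}m_J\le CN^{-d-1/2-3\delta}.$$
This proves (D) for $i=j$.

Cauchy's estimate gives
$$|\partial_yR(x,y)|\le CNR_J^*(x)\qquad\text{for }|y-\psi_J(x)|\le C_1/N.\tag{14}$$
Since $r_d-1\ge d+1/2$, this proves the first bound in (12).

*Second exclusion.* Put $\phi_\omega(x)=R(x,\psi^j_\omega(x))$, so that $g=\phi_\omega\circ u$. By (A), Lemma 5 and (14), Lemma 4 applies on $J\cap\Omega_j$ with $m=Cm_J$ and $\sigma=\sigma_j$.

For $0<|k|\le M$, put $t_k=|k\cdot\omega|/|k|$. Then $t_k\ge M^{-\nu}\ge\sigma_j$. Let $\rho$ run over the numbers $2^lM^{-\nu}$, $l\ge0$. By separation of the numbers $k\cdot\omega$, at most $C\rho M^\nu$ of these $k$ satisfy $\rho\le t_k<2\rho$. Cauchy–Schwarz in each such group gives
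$$|\nabla\mathcal L\Pi g|_\infty\le\sum_{0<|k|\le M}\frac{|\hat g_k|}{t_k}\le C\sum_\rho\Big(\frac{M^\nu}{\rho}\Big)^{1/2}\mathcal E_\rho(g,\omega).$$
Apply Minkowski's inequality and Lemma 4. Since $\sum_\rho\rho^{-\eta/2}\le CM^{\nu\eta/2}$, we obtain
$$\int_{J\cap\Omega_j}|\nabla\mathcal L\Pi g|_\infty^2\,d\omega\le CNM^{\nu(1+\eta)}\,N^{-d}m_J^2\le CN^{d+1+\delta}\,N^{-d}m_J^2 .$$
Now sum over $J$, using (13) and $2r_d=3d+1$. The total is at most $CN^{-2d-7\delta}$. By Chebyshev's inequality, the second bound in (12) fails on a set of measure at most $CN^{-3\delta}$. Discard this set too. ∎

### 3.5. The momentum shift and the new torus

Fix $\omega\in\Omega_{j+1}$, and now put $K=H_{j+1}\circ\Phi$. Then
$$K(\cdot,0)=\text{const}+e+g,\qquad\partial_\xi K(\cdot,0)=\omega+f+f_1,\qquad A:=\partial^2_\xi K(\cdot,0)=A_0+o(1),$$
where $f_1=Du^{-1}\partial_yR(u,v)$. By Lemma 6 and Cauchy's estimate,
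$$\|f_1\|_2\le CN^{-d-1/2-3\delta},\qquad|f_1|_\infty\le CN^{-d+1/2-2\delta}.$$

The functions $e,g,f,f_1,A$ are bounded on the strip of width $1/N$. We replace them by their truncations at degree $M$, keeping the same names. This introduces only negligible errors.

Define the momentum shift
$$\zeta=b-\nabla\mathcal L(e+g),$$
where $b\in\mathbb R^d$ is determined by $\langle f+f_1+A\zeta\rangle=0$. This is possible because $\langle A\rangle$ has a bounded inverse. From (5), (B) and (12),
$$|\zeta|_\infty\le CN^{-d-2\delta}.$$

We straighten the flow in two steps, because $f_1$ is much smaller in $L^2$ than in the supremum norm. Put
$$q_1=f_1-\langle f_1\rangle,\qquad q_2=f+\langle f_1\rangle+A\zeta,\qquad w_i=\mathcal Lq_i .$$
Both $q_i$ have mean zero and degree at most $2M$. By (5),
$$\begin{aligned}|q_1|_\infty&\le CN^{-d+1/2-2\delta},&\qquad M|w_1|_\infty&\le N^{-1/2-2\delta},\\ |q_2|_\infty&\le CN^{-d-2\delta},& M|w_2|_\infty&\le N^{-3\delta/2}.\end{aligned}\tag{15}$$
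Set $U_i=\mathrm{id}+w_i$ and $U=U_1\circ U_2$. Define
$$u^+=u\circ U,\qquad v^+=(v+Du^{-T}\zeta)\circ U .$$
The form $v^+\cdot du^+=U^*(v\cdot du+\zeta\cdot d\theta)$ is closed. Condition (D) is already proved, so it remains to check (A), (B) and (C).

*Conditions (A) and (C).* On the strip of width $1/M$, (15) and Bernstein's inequalities give
$$M|U-\mathrm{id}|+|DU-\mathrm{Id}|\le CN^{-3\delta/2}.$$
On the strip of width $2/M$ we have $|D^2u|+|D^2v|\le CN$ and $|\zeta|+M^{-1}|D\zeta|\le CN^{-d-2\delta}$. Hence $u^+-u$, $v^+-v$ and their first derivatives are $O(N^{-3\delta/2})$ on the strip of width $1/M$. This gives (A). The identity
$$\psi^+-\psi=(Du^{-T}\zeta)\circ u^{-1}$$
gives (C).

*The energy error.* By construction, $e+g+\omega\cdot\zeta$ is constant. Hence Taylor's formula and (7) give
$$K(\theta,\zeta(\theta))=\text{const}+(f+f_1)\cdot\zeta+O(|\zeta|^2)+O(N^{-10d}).$$
The function $H_{j+1}(u^+,v^+)$ is the left side composed with $U$. Therefore
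$$\|e^+\|_2\le CN^{-2d-4\delta}\le M^{-2d-3\delta}.$$

*The frequency error.* By (7) and Cauchy's estimate, $|\partial_\xi^3K|\le CN$ for $|\xi|\le1/(2N)$. Thus
$$\partial_\xi K(\theta,\zeta(\theta))=\omega+q_1+q_2+O(N^{1-2d-4\delta}).$$
On the other hand,
$$DU\,\omega=\omega+q_1\circ U_2+q_2+(Dw_1\circ U_2)\,q_2 .$$
Compose the first identity with $U$ and subtract the second:
$$DU\,f^+=(q_1\circ U_1-q_1)\circ U_2+(q_2\circ U-q_2)-(Dw_1\circ U_2)\,q_2+O(N^{1-2d-4\delta}).$$
By Bernstein's inequality and (15),
$$\begin{aligned}|f^+|_\infty&\le CM|q_1|_\infty|w_1|_\infty+CM|q_2|_\infty(|w_1|_\infty+|w_2|_\infty)+CN^{1-2d-4\delta}\\&\le CN^{-d-7\delta/2}\le M^{-d-3\delta}.\end{aligned}$$
This proves (B) and completes the induction.

### 3.6. Conclusion

Let $\Omega_\infty=\bigcap_j\Omega_j$. By Lemma 6, its complement in $\nabla h_0(B')$ has measure $o(1)$.

Fix $\omega\in\Omega_\infty$. By §3.5, $u^j$ converges in $C^1$ to a diffeomorphism $u$ that is $o(1)$-close to the identity. By (C) and Cauchy's estimates,
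$$\|\psi^{j+1}-\psi^j\|_{C^d}\le CN_{j+1}^dN_j^{-d-3\delta/2}\le N_j^{-\delta}.$$
So $\psi^j$ converges in $C^d$ to a closed form $\psi_\omega$ that is $o(1)$-close to $a$.

Since $H_j\to H$ in $C^1$, condition (B) shows that the graph of $\psi_\omega$ is a KAM torus of frequency $\omega$. It lies in the region where the cutoff equals $1$.

Finally, fix $x$ and let $j\to\infty$ in (8). The map $a\mapsto\psi_{\nabla h_0(a)}(x)$ differs from the identity by a map with Lipschitz constant $o(1)$. Its domain has measure $|B'|-o(1)$. Its image therefore has measure at least $|B'|-o(1)$, which exceeds $|B|-\mu$ for large $N_0$. ∎

## 4. Proof of Theorem 2

We realize the map as the time-one map of a Hamiltonian flow. Such suspensions are classical (see Douady [4]). We give the argument because we can afford only an arbitrarily small loss of derivatives.

Let $\|F-F_0\|_{C^s}\le\varepsilon$. Fix a convex open set $B'\Subset B$ with $|B\setminus B'|<\mu/2$. Near $\mathbb T^n\times\overline{B'}$, the exact symplectic map $G=F_0^{-1}\circ F$ is given by
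$$x'=x+\partial_{y'}S(x,y'),\qquad y=y'+\partial_xS(x,y'),$$
where $S$ is periodic in $x$. After a cutoff away from $B'$, $S$ is defined on $\mathbb T^n\times\mathbb R^n$ and $\|S\|_{C^{s+1}}\le C\varepsilon$. Take a Littlewood–Paley decomposition
$$S=\sum_{j\ge1}S_j,\qquad|D^mS_j|\le C_m\varepsilon\,2^{j(m-s-1)}.$$

Choose consecutive intervals $I_j\subset(\frac14,\frac34)$ of length $c/j^2$. Choose smooth functions $\beta_j$ rising from $0$ to $1$ inside $I_j$, with $|\beta_j^{(m)}|\le C_mj^{2m}$. The generating functions $\sum_j\beta_j(t)S_j$ define an isotopy from the identity to $G$. Its Hamiltonian is $K=\sum_jK_j$, where
$$K_j(t,x',y')=\beta_j'(t)\,S_j\big(x(t,x',y'),y'\big).$$

For $t\in I_j$, only $S_1,\dots,S_j$ occur in the generating function. By the implicit function theorem, the derivatives of $x(t,x',y')$ of order $m\ge1$ are then $O(2^{j(m-1)})$. Hence
$$|D^mK_j|\le C_m\varepsilon\,j^2\,2^{j(m-s-1)}.$$
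By interpolation and summation, $\|K\|_{C^r}\le C\varepsilon$ for every $r<s+1$. Since $s+1>r_{n+1}$, we may take $r>r_{n+1}$.

The map $F$ is the time-one map of $h(y)+K(t,x-t\nabla h(y),y)$. This function extends periodically in $t$, because $K$ vanishes near $t=0$ and $t=1$. Let $E$ be the variable conjugate to $t$, and consider
$$\widetilde H=\exp\big(E+h(y)+K(t,x-t\nabla h(y),y)\big)\tag{16}$$
on $\mathbb T^{n+1}\times B'\times(0,1)$. It is $O(\varepsilon)$-close in $C^r$ to $\exp(E+h(y))$. The latter is nondegenerate, since its gradient is $e^{E+h}(\nabla h,1)$. So Theorem 1 applies.

On each KAM torus of $\widetilde H$, the speed $\dot t=\widetilde H$ is constant. The last component of $u-\mathrm{id}$ is therefore invariant under a minimal linear flow, so it is constant. It follows that the section $t=0$ projects to an $F$-invariant Lagrangian graph, on which $F$ is $C^1$-conjugate to the translation by $(\omega_1,\dots,\omega_n)/\omega_{n+1}$. The fibrewise estimate of Theorem 1, taken at $t=0$, gives the measure estimate. ∎

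## 5. Proof of Theorem 3

Here $r_d=\frac{3n}2+2$. We may assume that $r$ is close to $r_d$.

### 5.1. A necessary condition

Orbits on an invariant Lagrangian graph minimize the action [7]. We recall the short proof for $F_V$.

On the universal cover write $\psi=\nabla\Sigma$. The induced map $\gamma(x)=x+\psi(x)+\nabla V(x)$ is a Lipschitz bijection, and $\psi(\gamma(x))=\gamma(x)-x$. Put
$$\Lambda(x,x')=\tfrac12|x'-x|^2+V(x)+\Sigma(x)-\Sigma(x').$$
For fixed $x'$, this function is coercive in $x$, and $\partial_x\Lambda=\gamma(x)-x'$. So its minimum is at $x=\gamma^{-1}(x')$. Both partial derivatives of $\Lambda$ vanish on the graph of $\gamma$, so $\Lambda$ is constant there. Hence orbit segments on the graph minimize $\sum_t\big(\frac12|x_{t+1}-x_t|^2+V(x_t)\big)$ with fixed endpoints.

For an integer $T\ge1$, put $\xi_t=(1-|t|/T)_+$. Take the second variation with profile $\xi_{t-t_0}$ in each coordinate direction, and add the results. Every orbit on an invariant Lagrangian graph satisfies
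$$\sum_t\xi_{t-t_0}^2\,\Delta V(x_t)\ge-\frac{2n}{T}\qquad\text{for all }t_0\in\mathbb Z.\tag{17}$$

### 5.2. Proof of (b)

Take $\varphi\in C_c^\infty(\mathbb R^n)$ with $\varphi\ge0$, $\int\varphi=1$ and $\varphi(0)=1$. For large $T$, define $Q$ by $Q^n=(2n+3)T$. Let $V$ be the mean-zero solution on $\mathbb T^n$ of
$$\Delta V=T^{-2}\big(1-Q^n\varphi(Qx)\big),$$
with the bump periodized. Then
$$\|V\|_{W^r}\le CT^{-2}Q^{n/2+r-2}\le CQ^{r-r_d}\longrightarrow0 .$$

An invariant graph would contain an orbit with $x_0=0$. For this orbit and $t_0=0$, the left side of (17) is at most
$$\frac2T-\frac{Q^n}{T^2}=-\frac{2n+1}{T},$$
a contradiction.

### 5.3. Proof of (a)

Take $\varphi\in C_c^\infty(\mathbb R^n)$ with $\Delta\varphi=1$ on $[-1,1]^n$. Fix $\tau\in(0,1)$ with $r+\frac32\tau<r_d$. For a large integer $Q$, put
$$T=\lfloor Q^{n-\tau}\rfloor,\qquad\alpha=LQ^{-2}T^{-3/2},\qquad V(x)=\alpha\sum_{i\in\mathbb Z^n}\epsilon_i\,\varphi(Qx-i).$$
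The $\epsilon_i$ are independent uniform signs indexed by $(\mathbb Z/Q\mathbb Z)^n$, and $L$ is a constant chosen below. For every choice of signs, $\|V\|_{C^r}\le C\alpha Q^r\to0$ as $Q\to\infty$.

Let $\mathcal M_V$ be the closed set of initial conditions whose orbits satisfy (17). It is periodic in $y$ and contains every invariant Lagrangian graph. We show that its expected measure is small. Fix an integer $J\ge1$ and an initial condition $(x_0,y_0)$.

*An auxiliary orbit.* Let $V_0,V_1,\dots$ be independent copies of $V$. Starting from $(x_0,y_0)$, define up to time $2JT$
$$\tilde y_{t+1}=\tilde y_t+\nabla V_t(\tilde x_t),\qquad\tilde x_{t+1}=\tilde x_t+\tilde y_{t+1}.$$
For $m=1,\dots,J$, put
$$Z_m=\sum_t\xi^2_{t-(2m-1)T}\,\Delta V_t(\tilde x_t).$$
These sums involve disjoint blocks of time. The variables $\Delta V_t(\tilde x_t)$ are martingale differences. They are bounded by $C\alpha Q^2$ and have conditional variance at least $\alpha^2Q^4$.

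Note that $\alpha Q^2\sqrt T=L/T$. Conditionally on the past before block $m$, we therefore have
$$\mathbb EZ_m=0,\qquad\mathbb EZ_m^2\ge c(L/T)^2,\qquad\mathbb EZ_m^4\le C(L/T)^4,$$
the last by Burkholder's inequality. Hölder's inequality gives $\mathbb E(Z_m)_-=\frac12\mathbb E|Z_m|\ge cL/T$. By the Paley–Zygmund inequality, there are $c_1,p>0$, depending only on $n$ and $\varphi$, such that $Z_m\le-c_1L/T$ with conditional probability at least $p$.

Fix $L>2n/c_1$. Then
$$\mathbb P\big(Z_m\ge-2n/T\text{ for all }m\le J\big)\le(1-p)^J.\tag{18}$$

*The auxiliary orbit rarely revisits a bump.* The sequence $\tilde y_t$ is a martingale with increments at most $C\alpha Q$. By Doob's inequality,
$$\mathbb E\max_{t\le2JT}|\tilde x_t-x_0-ty_0|\le C(JT)^{3/2}\alpha Q=CJ^{3/2}L/Q .$$
So this maximum is at most $Q^{-1}\log Q$ with probability tending to $1$ as $Q\to\infty$, uniformly in the initial condition.

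Call $y_0$ *good* if $\operatorname{dist}(ty_0,\mathbb Z^n)\ge3Q^{-1}\log Q$ for $1\le t\le2JT$. The other $y_0\in[0,1]^n$ have measure at most $CJT(Q^{-1}\log Q)^n$, which tends to $0$. If $y_0$ is good, then with probability tending to $1$ the points $\tilde x_t$ are $Q^{-1}\log Q$-separated in $\mathbb T^n$. In that event, no bump is visited twice.

*Coupling with the true orbit.* Build $V$ by taking each sign $\epsilon_i$ from the copy $V_t$, where $t$ is the first time that $\tilde x_t$ lies in the support of the $i$-th bump. If there is no such time, take the sign from a further independent copy. Since $\tilde x_t$ depends only on $V_0,\dots,V_{t-1}$, these signs are independent and uniform. Thus $V$ has the required law.

If no bump is visited twice, the $F_V$-orbit of $(x_0,y_0)$ coincides with the auxiliary orbit, and $\Delta V(x_t)=\Delta V_t(\tilde x_t)$. By (18) and Fubini's theorem,
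$$\limsup_{Q\to\infty}\ \mathbb E\,\big|\mathcal M_V\cap(\mathbb T^n\times[0,1]^n)\big|\le(1-p)^J .$$
Take $J$ large and then $Q$ large. Some choice of signs gives (a).

### 5.4. Flows

Take $\beta\in C_c^\infty(0,1)$ with $\int\beta=1$. The time-one map of $\frac12|y|^2-\beta(t)V(x-ty)$ is exactly $F_V$. As in (16), extend this function periodically in $t$ and put
$$H=\exp\big(E+\tfrac12|y|^2-\beta(t)V(x-ty)\big).$$
Both $C^r(\mathbb T^{d})$ and $W^r(\mathbb T^{d})$ are algebras. Hence $e^{-\beta(t)V(x)}-1$ is small in the same norm as $V$. The shear $x\mapsto x-ty$ is smooth, so $H-\exp(E+\frac12|y|^2)$ is small in that norm on $\mathbb T^d\times B$.

The section $t=0$ of an invariant Lagrangian graph of $H$ projects to an invariant Lagrangian graph of $F_V$. In case (b), $H$ therefore has none.

In case (a), the section at time $t$ of any such graph projects into the image of $\mathcal M_V$ under the time-$t$ map. That map preserves volume and changes $y$ by a bounded amount, and $E$ is bounded on $B$. So the union of the graphs has measure at most $C\,|\mathcal M_V\cap(\mathbb T^n\times[0,1]^n)|$, which is as small as we wish. ∎
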